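\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Av}{\mathbb A}
\newcommand{\II}{\mathcal I}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\iii}{\mathtt i}
\newcommand{\jjj}{\mathtt j}
\newcommand{\uuu}{\mathtt u}
\newcommand{\vvv}{\mathtt v}
\newcommand{\fii}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\re}{Re}
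\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The $L^q$-spectrum of self-conformal measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K\"aenm\"aki showed that separation of the pre-Schwarzian cocycle is a generic property of planar conformal iterated function systems and that it forces exponential separation. We show that it also controls the way in which the cylinders rotate. As a result, the projection of every ergodic measure has either the expected dimension or an integer dimension. On the line we prove the same for every exponentially separated $\CC^\infty$ system, while in the plane exponential separation alone is not enough. It follows that, for $q>1$, the $L^q$-spectrum of a self-conformal measure of such a system is the minimum of its symbolic spectrum and of one affine function for each integer between zero and the ambient dimension. On the line this answers the question of B\'ar\'any, Kolossv\'ary, and Troscheit whether Usuki's theorem on M\"obius systems extends to analytic systems.
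\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Moment scaling and exponential separation}

Let $d\in\{1,2\}$, identify $\R^2$ with $\C$, and let $\Omega\subset\R^d$ be a bounded convex domain. In this paper a \emph{conformal iterated function system} is a tuple $\Phi=(\fii_i)_{i\in\II}$, where $\II=\{1,\ldots,N\}$ and $N\ge2$, of injective maps $\ol\Omega\to\Omega$ with $0<|\fii_i'|<1$. The maps are assumed to be $\CC^\infty$ near $\ol\Omega$ when $d=1$ and holomorphic near $\ol\Omega$ when $d=2$. We write $\fii_\uuu=\fii_{u_1}\circ\cdots\circ\fii_{u_n}$ for $\uuu\in\II^n$, and $\|\cdot\|$ for the supremum norm on $\ol\Omega$. The canonical projection $\pi$ maps $\II^\N$ onto the attractor $X$. The system satisfies the \emph{exponential separation condition} if there is $c>0$ such that, for infinitely many $n$, we have $\|\fii_\uuu-\fii_\vvv\|\ge c^n$ for all distinct $\uuu,\vvv\in\II^n$.

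A positive probability vector $\mathbf p$ defines the \emph{self-conformal measure} $\mu_{\mathbf p}=\pi\mathbf p^\N$. Its \emph{$L^q$-spectrum} is
\[
 \tau(q)=\lim_{k\to\infty}-\frac1k\log\sum_{E\in\DD_k}\mu_{\mathbf p}(E)^q,\qquad q>1,
\]
where $\DD_k$ is the partition into dyadic cubes of side $2^{-k}$ and logarithms are to base two. The limit exists by Peres and Solomyak \cite{PS}. In the absence of overlaps, $\tau(q)$ equals the \emph{symbolic spectrum} $\tilde\tau(q)$, the number determined by
\[
 \lim_{n\to\infty}\frac1n\log\sum_{\uuu\in\II^n}p_\uuu^q\|\fii_\uuu'\|^{-\tilde\tau(q)}=0,
 \qquad p_\uuu=p_{u_1}\cdots p_{u_n}.
\]

For exponentially separated self-similar systems on the line, Shmerkin \cite{Shmerkin} strengthened the dimension theorem of Hochman \cite{Hochman} to $\tau(q)=\min\{\tilde\tau(q),q-1\}$. Corso and Shmerkin \cite{CS} treated homogeneous self-similar measures in higher dimensions. Shmerkin and Usuki \cite{SU} recently introduced Markov-driven self-similar measures, a framework which includes self-conformal measures, and applied it to non-homogeneous slicing and to planar self-similar measures.

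For non-linear systems, Hochman's theorem has been extended by Rapaport \cite{Rapaport} on the line and by Feng and Rapaport \cite{FR} in the plane, but Shmerkin's formula is false. Usuki \cite{Usuki} discovered this for M\"obius systems on the line, and proved a dichotomy for those which are exponentially separated at every level: either the formula holds for all $q>1$, or it holds up to a threshold, beyond which $\tau$ is linear. B\'ar\'any, Kolossv\'ary, and Troscheit \cite[Section~1.2]{BKT} ask whether this extends to analytic systems. We prove that it does, even for $\CC^\infty$ systems, and we prove a planar counterpart. We know of no earlier formula for the spectrum of general overlapping non-linear systems in the plane.

\subsection{The pre-Schwarzian cocycle}

For $\iii=i_1\cdots i_n$ let $f_\iii=\fii_{i_n}\circ\cdots\circ\fii_{i_1}$. By the chain rule, the pre-Schwarzian derivative $f_\iii''/f_\iii'$ equals
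\begin{equation}\label{eq:cocycle}
 T_\iii=\sum_{k=1}^{|\iii|}\Bigl(\frac{\fii_{i_k}''}{\fii_{i_k}'}\circ f_{\iii|_{k-1}}\Bigr)f_{\iii|_{k-1}}',
\end{equation}
and this sum converges for infinite words as well. We say that $\Phi$ has \emph{separated pre-Schwarzians} if
\begin{equation}\label{eq:sep}
 T_\iii\not\equiv T_\jjj\quad\text{for all distinct }\iii,\jjj\in\II^\N\cup\II^*\text{ with }|\iii|=|\jjj|.
\end{equation}
This condition was introduced on the line in \cite{BKT} and carried to the plane by K\"aenm\"aki \cite{K}, who proved the following three facts for $d=2$. First, \eqref{eq:sep} implies the exponential separation condition \cite[Theorem~1.1]{K}. Second, with $\lambda=\max_i\|\fii_i'\|$, it holds whenever
\begin{equation}\label{eq:gap}
 \min_{i\ne j}\|T_i-T_j\|>\frac{2\lambda}{1-\lambda}\max_i\|T_i\|;
\end{equation}
see \cite[Section~4.5]{K}. Third, it holds on a $\CC^2$-open and dense subset of the systems whose generators extend conformally to a given simply connected neighborhood of $\ol\Omega$; see \cite[Sections~8 and~12]{K}.

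In those papers \eqref{eq:sep} serves to verify exponential separation. We put it to a second use. The imaginary part of a primitive of $T_\iii$ is the angle through which $f_\iii$ rotates, up to a constant. Thus \eqref{eq:sep} says that no two words have rotation angles differing by a constant. Since this concerns every pair of words, it remains valid on the support of an arbitrary invariant measure. That is what the spectrum calls for, as we have no control over the invariant measures which carry the moments of $\mu_{\mathbf p}$.

\subsection{Dimension of ergodic measures}

For a shift-invariant probability measure $\nu$ on $\II^\N$, let $h(\nu)$ be its entropy and $\chi(\nu)=-\int\log|\fii_{i_1}'(\pi(\sigma\iii))|\,d\nu(\iii)$ its Lyapunov exponent. If $\nu$ is ergodic, then $\pi\nu$ is exact-dimensional and $\dim(\pi\nu)\le\min\{d,h(\nu)/\chi(\nu)\}$, by Feng and Hu \cite[Theorem~2.8]{FH}. Our first result says that the dimension can only drop to an integer.

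\begin{theorem}\label{thm:dim}
Let $\Phi$ be a conformal iterated function system such that either
\begin{enumerate}
 \item $d=1$ and $\Phi$ satisfies the exponential separation condition, or
 \item $d=2$ and $\Phi$ has separated pre-Schwarzians.
\end{enumerate}
Then every ergodic measure $\nu$ satisfies
\[
 \dim(\pi\nu)=\min\Bigl\{d,\frac{h(\nu)}{\chi(\nu)}\Bigr\}
 \qquad\text{or}\qquad
 \dim(\pi\nu)\in\{0,\ldots,d-1\}.
\]
\end{theorem}

Theorem~\ref{thm:dim} is proved in Section~\ref{sec:proof}. The examples in Section~\ref{sec:examples} show that both exceptional values occur in the plane, and that (2) is false with exponential separation in place of \eqref{eq:sep}. The theorems of \cite{Rapaport,FR} concern Bernoulli measures, and \cite{Rapaport} requires analytic generators. For self-similar systems on the line, ergodic measures were treated by Jordan and Rapaport \cite{JR}, who deduced their result from Shmerkin's formula. We argue in the opposite direction.

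The proof follows the scheme of Hochman \cite{Hochman} and uses his inverse theorem \cite{HochmanRd}. From Rapaport \cite{Rapaport} we take the idea that a bounded number of derivatives detects exponential separation. In the plane one must also exclude measures which look, at small scales, like a family of parallel lines. We do so by a projection theorem for ergodic measures, and this is where \eqref{eq:sep} enters. For Gibbs measures such theorems go back to Hochman and Shmerkin \cite{HS} and Bruce and Jin \cite{BJ}. They rest on equidistribution of the rotations, which is not available for a general ergodic measure.

\subsection{Consequences for the spectrum}

Put $e(\nu)=-\sum_i\nu([i])\log p_i$, so that $e(\nu)\ge h(\nu)$, and define
\begin{equation}\label{eq:alpha}
 \alpha_k=k+\inf\Bigl\{\frac{e(\nu)-h(\nu)}{\chi(\nu)}:\nu\text{ is ergodic and }\dim(\pi\nu)\le k\Bigr\}.
\end{equation}
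These numbers do not depend on $q$.

\begin{theorem}\label{thm:Lq}
Let $\Phi$ be a conformal iterated function system and $\mathbf p$ a positive probability vector.
\begin{enumerate}
 \item If $d=1$ and $\Phi$ satisfies the exponential separation condition, then
 \[
  \tau(q)=\min\{\tilde\tau(q),\ q-1,\ \alpha_0q\}\qquad\text{for all }q>1.
 \]
 \item If $d=2$ and $\Phi$ has separated pre-Schwarzians, then
 \[
  \tau(q)=\min\{\tilde\tau(q),\ 2(q-1),\ \alpha_1q-1,\ \alpha_0q\}\qquad\text{for all }q>1.
 \]
\end{enumerate}
In both formulas $\alpha_0$ may be replaced by the Frostman exponent $\lim_{q\to\infty}\tau(q)/q$ of $\mu_{\mathbf p}$.
\end{theorem}

Theorem~\ref{thm:Lq} is proved in Section~\ref{sec:var}. The functions $\tilde\tau(q)/q$ and $(q-1)/q$ are nondecreasing, so once $\alpha_0q$ attains the minimum in (1), it does so for all larger $q$. This is Usuki's dichotomy, and it answers the question in \cite{BKT}. By the genericity result quoted above, the formula in (2) holds for an open and dense set of planar systems, simultaneously for all $\mathbf p$ and $q$.

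\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains the distortion and entropy estimates. The projection theorem is proved in Section~\ref{sec:proj}, which is not needed on the line. Section~\ref{sec:dim} proves Theorem~\ref{thm:dim}, and Section~\ref{sec:Lq} derives Theorem~\ref{thm:Lq} from it and gives the examples.

\section{Limit charts and entropy}\label{sec:prelim}

In Section~\ref{sec:charts} we integrate the cocycle to a family of charts. In Section~\ref{sec:process} we record that the past and the future of an ergodic process share little information, and in Section~\ref{sec:comp} we apply this to the small-scale structure of the projected measure. No separation is assumed in this section.

We fix $o\in X$ and $b\in\N$ with $\lambda^b\le\frac12$. The letter $C$ denotes a constant which depends only on $\Phi$ and may change from line to line.

\subsection{Distortion and limit charts}\label{sec:charts}

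For $\iii\in\II^\N\cup\II^*$ define the \emph{chart} $G_\iii$ on $\ol\Omega$ by $G_\iii(o)=0$ and $G_\iii'(z)=\exp\int_o^zT_\iii$. For a finite word, $G_\iii=(f_\iii-f_\iii(o))/f_\iii'(o)$. For infinite words these are the limit geometries familiar from the theory of regular Cantor sets; see \cite{MY}.

\begin{lemma}\label{lem:dist}
For all $\uuu\in\II^*$, $z,w\in\ol\Omega$, and $j\ge1$,
\[
 C^{-1}\|\fii_\uuu'\||z-w|\le|\fii_\uuu(z)-\fii_\uuu(w)|\le\|\fii_\uuu'\||z-w|,
 \qquad \|\fii_\uuu^{(j)}\|\le C_j\|\fii_\uuu'\|.
\]
The charts are uniformly bi-Lipschitz. If $\iii$ and $\jjj$ share their first $n$ letters, then $\|T_\iii-T_\jjj\|+\|G_\iii-G_\jjj\|\le C\lambda^n$. Finally, for $k\in\II$,
\begin{equation}\label{eq:peel}
 G_\iii\circ\fii_k=G_\iii(\fii_k(o))+(G_\iii\circ\fii_k)'(o)\,G_{k\iii}.
\end{equation}
\end{lemma}

\begin{proof}
The $k$-th term of \eqref{eq:cocycle} is at most $C\lambda^k$. Hence the $T_\iii$ are uniformly bounded, $\|\fii_\uuu'\|\le C|\fii_\uuu'|$ on $\ol\Omega$, and the estimate for a common prefix holds. Suppose that the derivative bound is known up to order $j$. Differentiating \eqref{eq:cocycle} termwise then bounds the derivatives of $T_\iii$ up to order $j-1$, uniformly in $\iii$. Differentiating $f_\iii''=T_\iii f_\iii'$ gives the bound of order $j+1$.

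The upper Lipschitz bound follows from convexity. The quotient $|\fii_i(z)-\fii_i(w)|/(|\fii_i'(z)||z-w|)$ is $1+O(|z-w|)$, and it is bounded away from zero by injectivity and compactness. It is therefore at least $2^{-C|z-w|}$. Multiplying along the orbits of $z$ and $w$, whose distance decays geometrically, gives the lower bound. The remaining claims are now immediate for finite words, as $f_{k\iii}=f_\iii\circ\fii_k$, and they pass to the limit.
\end{proof}

Write $[z]_k$ for the cube of $\DD_k$ containing $z$. To a finite word we attach its \emph{level} and its \emph{cube},
\[
 \ell(\uuu)=\lfloor-\log\|\fii_\uuu'\|\rfloor\qquad\text{and}\qquad\Delta(\uuu)=[\fii_\uuu(o)]_{\ell(\uuu)}.
\]

\subsection{The coding process}\label{sec:process}

From here until the end of Section~\ref{sec:dim} we fix an ergodic measure $\nu$ and write $h=h(\nu)$, $\chi=\chi(\nu)$, $\mu=\pi\nu$, and $\beta=\dim\mu$. Let $(a_k)_{k\in\Z}$ be the stationary process whose one-sided law is $\nu$, and put
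\[
 \FF_k=\sigma(a_j:j\le k),\qquad \iii_k=a_ka_{k-1}\cdots,\qquad x_k=\pi(a_{k+1}a_{k+2}\cdots).
\]
Let $\mu_k$ be the conditional law of $x_k$ given $\FF_k$. We also write $x=x_0$, $\FF^+=\sigma(a_j:j>0)$, $F_n=a_1\cdots a_n$, and $P_n=a_{-n+1}\cdots a_0$. Thus $x$ has law $\mu$, and $x_{-n}=\fii_{P_n}(x)$.

Shannon entropy is denoted by $H$ and mutual information by $I$. We often use, without comment, that $H(U\mid\BB)\le\log M$ when $\BB$ confines $U$ to at most $M$ values. Exact-dimensionality gives $-\frac1n\log\mu([x]_n)\to\beta$ almost surely and $H([x]_n)=\beta n+o(n)$. Since $H(F_n\mid\FF_0)=H(P_n\mid\FF^+)=hn$ and $H(F_n)=hn+o(n)$, and since $F_{bn}$ determines $x$ up to $C2^{-n}$, we have
\begin{equation}\label{eq:indep}
 I(F_n;\FF_0)=o(n),\qquad I(P_n;\FF^+)=o(n),\qquad I([x]_n;\FF_0)=o(n).
\end{equation}
By the ergodic theorem, $\ell(F_n)/n\to\chi$ in $L^1$. The level takes at most $Cn$ values, and the cubes $\Delta(F_n)$ and $[x]_{\ell(F_n)}$ confine each other to $C$ values. Replacing $\ell(F_n)$ by $\lfloor\chi n\rfloor$ thus changes entropies by $o(n)$, and for $0\le L=O(n)$ we get
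\begin{equation}\label{eq:cube}
 H(\Delta(F_n))=\beta\chi n+o(n),\qquad H([x]_{\ell(F_n)+L}\mid\Delta(F_n))=\beta L+o(n).
\end{equation}

The next lemma says that information of size $o(n)$ does not help in guessing.

\begin{lemma}\label{lem:guess}
Let $W_n$ be finitely-valued random variables with mass functions $\omega_n$ such that $-\frac1n\log\omega_n(W_n)\to\gamma_0$ in probability. Let $\BB_n$ be $\sigma$-algebras with $I(W_n;\BB_n)=o(n)$. If $\gamma<\gamma_0$ and $L_n$ is a $\BB_n$-measurable set of $O(2^{\gamma n})$ values, then $\PP(W_n\in L_n)\to0$.
\end{lemma}

\begin{proof}
Let $\omega_n'$ be the conditional mass function given $\BB_n$, and put $\xi=\omega_n'(W_n)/\omega_n(W_n)$. Then $\EE\log\xi=I(W_n;\BB_n)$ and $\EE\xi^{-1}\le1$, so $\EE\log^+\xi=o(n)$. Fix $\gamma'\in(\gamma,\gamma_0)$. By Markov's inequality, $\omega_n'(W_n)\le2^{-\gamma'n}$ with probability tending to one. The probability that this holds and $W_n\in L_n$ is $O(2^{(\gamma-\gamma')n})$.
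\end{proof}

\subsection{Components}\label{sec:comp}

For a probability measure $\eta$ write $H_m(\eta)=\frac1mH(\eta,\DD_m)$. The \emph{component} $\eta^{z,k}$ is the normalized restriction of $\eta$ to $[z]_k$, rescaled to the unit cube. For a bounded function $f$ of a measure, put
\[
 \Av(f)=\limsup_{n\to\infty}\frac1n\sum_{k<n}\EE f(\mu^{x,k}).
\]
Since $m\EE H_m(\mu^{x,k})=H([x]_{k+m})-H([x]_k)$, for each $m$ we have
\begin{equation}\label{eq:mean}
 \lim_{n\to\infty}\frac1n\sum_{k<n}\EE H_m(\mu^{x,k})=\beta.
\end{equation}

For a finite measure $\eta$, for $1\le j\le d$, and for $\gamma\ge0$, define
\[
 Q^j_{m,\gamma}(\eta)=\sup\eta(\Pi^{-1}(E)),
\]
where $\Pi$ runs over the orthogonal projections of rank $j$ and $E$ over the unions of at most $2^{\gamma m}$ open balls of radius $2^{-m}$. A probability measure has at most $2^{\gamma m}$ cubes of mass at least $2^{-\gamma m}$, and hence
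\begin{equation}\label{eq:QH}
 H_m(\Pi\eta)\ge\gamma(1-Q^j_{m,\gamma}(\eta))
\end{equation}
for every probability measure $\eta$ and every $\Pi$ of rank $j$.

To pass from scale to time we use the stopping times $t(k)=\min\{n:\|\fii_{F_n}'\|\le2^{-k}\}$. We have $t(k)\le bk$, and $k\mapsto t(k)$ is at most $C$-to-one. Therefore
\begin{equation}\label{eq:time}
 \sum_{k<n}c_{t(k)}\le C\sum_{j\le bn}c_j\qquad\text{whenever all }c_j\ge0.
\end{equation}

\begin{lemma}\label{lem:transfer}
We have $\Av(Q^j_{m,\gamma})\le C\,\EE Q^j_{m,\gamma}(G_{\iii_0}\mu_0)$ for all $j$, $m$, and $\gamma$.
\end{lemma}

\begin{proof}
Write $Q=Q^j_{m,\gamma}$ and $t=t(k)$. The functional $Q$ is monotone, sublinear, and translation invariant. Conditioning on $\FF_t$ gives $\mu=\EE(\fii_{F_t}\mu_t)$, and each $\fii_{F_t}\mu_t$ charges at most $C$ cubes of $\DD_k$. Hence $\EE Q(\mu^{x,k})\le C\,\EE Q((2^k\fii_{F_t})\mu_t)$.

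The map $2^k\fii_{F_t}$ is $G_{\iii_t|_t}$ followed by a similarity of ratio in $[C^{-1},1]$, and $\|G_{\iii_t|_t}-G_{\iii_t}\|\le2^{-m}$ for large $k$. As a ball of radius $C2^{-m}$ is covered by boundedly many balls of radius $2^{-m}$, we obtain $\EE Q(\mu^{x,k})\le C\,\EE Q(G_{\iii_t}\mu_t)$. The claim follows from \eqref{eq:time} and stationarity.
\end{proof}

\begin{lemma}\label{lem:uniform}
Let $0\le\gamma<\beta$. Then $\Av(Q^d_{m,\gamma})\to0$ and $\Av(|H_m-\beta|)\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
The charts are uniformly bi-Lipschitz, so $Q^d_{m,\gamma}(G_{\iii_0}\mu_0)$ is at most the $\mu_0$-mass of the $C2^{\gamma m}$ heaviest cubes of $\DD_m$. These form an $\FF_0$-measurable list. The expectation of their mass is the probability that $[x]_m$ is on the list, and it tends to zero by \eqref{eq:indep} and Lemma~\ref{lem:guess}. Lemma~\ref{lem:transfer} gives the first claim. Letting $\gamma\uparrow\beta$ in \eqref{eq:QH} yields $\Av((\beta-H_m)^+)\to0$, and the second claim follows from \eqref{eq:mean}.
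\end{proof}

\section{Projections in the plane}\label{sec:proj}

Throughout this section $d=2$, the system has separated pre-Schwarzians, and $\beta>1$. Our aim is to show that most components project to measures of nearly full entropy, in all directions at once.

\begin{proposition}\label{prop:proj}
For every $0\le\gamma<1$ we have $\Av(Q^1_{m,\gamma})\to0$ as $m\to\infty$.
\end{proposition}

Magnifying a projection makes its direction evolve, and Section~\ref{sec:dir} describes the resulting stationary processes. In Sections~\ref{sec:noise} and~\ref{sec:full} we show that the direction in any such process has full entropy. In Section~\ref{sec:all} we deduce the proposition by counting tubes.

\subsection{Direction processes}\label{sec:dir}

Let $\Pi_\theta(z)=\re(e^{i\theta}z)$. By \eqref{eq:peel}, the recursion
\begin{equation}\label{eq:rec}
 \theta_{k+1}=\theta_k+\arg(G_{\iii_k}\circ\fii_{a_{k+1}})'(o)\pmod{2\pi}
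\end{equation}
has the effect that
\begin{equation}\label{eq:zoom}
 \Pi_{\theta_0}G_{\iii_0}(x)=|(G_{\iii_0}\circ\fii_{F_k})'(o)|\,\Pi_{\theta_k}G_{\iii_k}(x_k)+\Pi_{\theta_0}G_{\iii_0}(\fii_{F_k}(o)).
\end{equation}
A \emph{direction process} is a stationary extension $(a_k,\theta_k)_{k\in\Z}$ of the coding process, with $\theta_k\in[0,2\pi)$, which satisfies \eqref{eq:rec} and in which $\theta_0$ is conditionally independent of $\FF^+$ given $\FF_0$.

The angle $\theta_k$ is measured in the chart. The corresponding angle at the point $x_k$ is $\vartheta_k=\theta_k+\arg G_{\iii_k}'(x_k)$, modulo $2\pi$. Differentiating \eqref{eq:peel} gives
\begin{equation}\label{eq:rec2}
 \vartheta_{k+1}=\vartheta_k+\arg\fii_{a_{k+1}}'(x_{k+1})\pmod{2\pi}.
\end{equation}
So the increments of $\theta$ depend on the past, and those of $\vartheta$ on the future. The following lemma is an instance of the principle that an isometric direction carries no entropy; compare Ledrappier and Young \cite{LY} and Austin \cite{Austin}.

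\begin{lemma}\label{lem:neutral}
Every direction process satisfies $I(F_n;\FF_0,\theta_0)=o(n)$ and $I(P_n;\FF^+,\vartheta_0)=o(n)$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:indep} and the conditional independence. For the second, divide the circle into $2^m$ equal arcs and let $A_k$ be the arc containing $\vartheta_k$. By \eqref{eq:rec2}, the arc $A_0$ and the letters $a_i$, $i>-jn$, confine $A_{-jn}$ to two values. Splitting $P_{kn}$ into $k$ blocks from the right, the chain rule and stationarity give
\[
 hkn-m\le H(P_{kn}\mid\FF^+,A_0)\le k\bigl(H(P_n\mid\FF^+,A_0)+1\bigr).
\]
Letting $k\to\infty$ and then $m\to\infty$ yields $H(P_n\mid\FF^+,\vartheta_0)\ge hn-1$.
\end{proof}

\subsection{Gaussian noise}\label{sec:noise}

We need to follow entropy from scale to scale without the bounded errors of dyadic partitions, and for this we smooth by a Gaussian. Smoothed entropies play a similar role in the work of Kittle and Kogler \cite{KK}.

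Let $Z$ be a standard normal variable, independent of all others. Since the Gaussian maximizes differential entropy for a given variance, every real $\xi$ with $|\xi|\le M$ satisfies
\begin{equation}\label{eq:capacity}
 I(\xi;\xi+Z)\le\tfrac12\log(1+M^2).
\end{equation}

\begin{lemma}\label{lem:noise}
Let $\xi$ be a bounded real random variable, let $Y=2^s\xi+Z$, and let $\rho(y)=\EE(Z\mid Y=y)$.
\begin{enumerate}
 \item We have $\frac{d}{ds}I(\xi;Y)=1-\EE\rho(Y)^2$.
 \item We have $\rho'\le1$ and $\EE\rho'(Y)=\EE\rho(Y)^2$.
 \item For $\Lambda\ge1$ there is $C_\Lambda$, depending only on $\Lambda$, such that with probability at least $1-3/\Lambda$ we have $|\rho''(y)|\le C_\Lambda$ whenever $|y-Y|\le1/(8\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Guo, Shamai, and Verd\'u \cite[Theorem~1]{GSV}, the derivative of $I(\xi;\sqrt t\,\xi+Z)$ in $t$, in natural units, is half the mean square error of estimating $\xi$ from $\sqrt t\,\xi+Z$. For $t=4^s$ this error is $4^{-s}(1-\EE\rho(Y)^2)$, which gives (1).

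Let $M_y(w)=\EE(e^{-wZ}\mid Y=y)$. The density $\psi$ of $Y$ satisfies $\psi(y+w)=\psi(y)e^{-w^2/2}M_y(w)$. Hence $\rho=-\psi'/\psi$ and $\rho(y+w)=w-(\ln M_y)'(w)$. In particular $\rho'(y)=1-\operatorname{Var}(Z\mid Y=y)$, which gives (2).

As $\EE e^{|Z|}<3$, we have $\EE(e^{|Z|}\mid Y)\le\Lambda$ with probability at least $1-3/\Lambda$. In that case $M_Y$ is holomorphic and bounded by $\Lambda$ on the unit disc, with $M_Y(0)=1$. By the Schwarz lemma, $|M_Y-1|\le\frac12$ for $|w|\le1/(4\Lambda)$. Cauchy's estimate for $\ln M_Y$ gives (3).
\end{proof}

For a finite $\sigma$-algebra $\CC$ put $R_s(\xi\mid\CC)=\EE(Z\mid2^s\xi+Z,\CC)$. If $F$ is finitely-valued, then $I(\xi;Y\mid\CC)-I(\xi;Y\mid\CC,F)=I(F;Y\mid\CC)\ge0$. Applying Lemma~\ref{lem:noise}(1) on each atom and using the orthogonality of conditional expectations, we obtain
\begin{equation}\label{eq:score}
 \int_0^n\EE\bigl(R_s(\xi\mid\CC,F)-R_s(\xi\mid\CC)\bigr)^2\,ds\le I(F;2^n\xi+Z\mid\CC).
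\end{equation}

\subsection{The direction has full entropy}\label{sec:full}

We compare two pasts which share a future, as in the non-integrability arguments of Dolgopyat \cite{Dolgopyat}. Fix a direction process, and let $(a_k',\theta_k')$ be a conditionally independent copy of it given $(\FF^+,\vartheta_0)$. The two copies have the same future, the same point $x$, and the same angle $\vartheta_0$. We abbreviate $\theta=\theta_0$, $\theta'=\theta_0'$, $P=P_{bn}$, $P'=P_{bn}'$, and $F=F_{bn}$. By the definition of $\vartheta_0$,
\begin{equation}\label{eq:shift}
 \theta'=\theta+\im D(x)+2\pi J,\qquad\text{where}\qquad D(z)=\int_o^z(T_{\iii_0}-T_{\iii_0'})
\end{equation}
and $J$ is a bounded random integer.

Let $\CC=\sigma(P,P',J)$. By Lemma~\ref{lem:neutral} and the conditional independence, $P'$ has mutual information $o(n)$ with the whole unprimed process. Together with the first claim of that lemma, the chain rule, and symmetry, this gives
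\begin{equation}\label{eq:small}
 I(F;\theta,\CC)=o(n)\qquad\text{and}\qquad I(F;\theta',\CC)=o(n).
\end{equation}
Define $D_n$ in the same way as $D$, with both pasts truncated to $bn$ letters, so that $D_n$ is $\CC$-measurable. By Lemma~\ref{lem:dist} and Cauchy's estimates, on the convex hull of $X$ we have
\begin{equation}\label{eq:Dn}
 |D_n^{(j)}|\le C_j\qquad\text{and}\qquad|D^{(j)}-D_n^{(j)}|\le C_j2^{-n}\qquad\text{for all }j\ge0.
\end{equation}

\begin{lemma}\label{lem:nonzero}
Almost surely $D'(x)\ne0$.
\end{lemma}

\begin{proof}
We have $h\ge\beta\chi>0$. The Shannon--McMillan--Breiman theorem and Lemma~\ref{lem:guess} therefore give $\PP(P'=P)\to0$. So $\iii_0\ne\iii_0'$ almost surely, and by \eqref{eq:sep} the holomorphic function $D'$ does not vanish identically.

Suppose that $\PP(D'(x)=0)>0$. Then there are $j\ge1$ and $\eps>0$ such that $D^{(j)}(x)=0$ and $|D^{(j+1)}(x)|\ge2\eps$ with positive probability. On this event, for large $n$, the point $x$ lies in
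\[
 \{z\in X:|D_n^{(j)}(z)|\le C_j2^{-n}\text{ and }|D_n^{(j+1)}(z)|\ge\eps\}.
\]
By Taylor's formula, the distance $\delta$ between two points of this set satisfies $\eps\delta\le2C_j2^{-n}+C_{j+2}\delta^2$. Thus $\delta\le4C_j2^{-n}/\eps$ or $\delta\ge\eps/(2C_{j+2})$, and the set meets a bounded number of cubes of $\DD_n$. It is $\CC$-measurable, and $I([x]_n;\CC)=o(n)$ by \eqref{eq:small}. This contradicts Lemma~\ref{lem:guess}.
\end{proof}

By \eqref{eq:small}, the future has almost no influence on the law of $\theta$ or on that of $\theta'$. By \eqref{eq:shift} and Lemma~\ref{lem:nonzero}, a small change of the future translates one of these laws relative to the other. The next proof shows that the two facts are compatible only if the laws are flat at most scales.

\begin{lemma}\label{lem:full}
Every direction process satisfies $H([\theta_0]_n\mid P_{bn},F_{bn})\ge n-o(n)$.
\end{lemma}

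\begin{proof}
Put $\tilde\theta=\theta+\EE(\theta'-\theta\mid\CC,F)$. Since $F$ determines $x$ up to $C2^{-n}$, it follows from \eqref{eq:shift} and \eqref{eq:Dn} that $|\tilde\theta-\theta'|\le C2^{-n}$. By \eqref{eq:capacity}, applied conditionally on $(\theta',\CC)$,
\[
 I(F;2^n\tilde\theta+Z\mid\CC)\le I(F;\theta'\mid\CC)+I(F;2^n(\tilde\theta-\theta')+Z\mid\theta',\CC)=o(n).
\]
Also $I(F;2^n\theta+Z\mid\CC)=o(n)$. Let $s$ be uniformly distributed on $[0,n]$, independently of everything else, and put
\[
 R=R_s(\theta\mid\CC),\qquad\tilde R=R_s(\tilde\theta\mid\CC),\qquad\hat R=R_s(\theta\mid\CC,F)=R_s(\tilde\theta\mid\CC,F).
\]
The last equality holds because $\tilde\theta-\theta$ is a function of $(\CC,F)$. By \eqref{eq:score}, the $L^2$-distances between $R$, $\tilde R$, and $\hat R$ tend to zero as $n\to\infty$. Write $\tilde R=\rho(Y)$, where $Y=2^s\tilde\theta+Z$ and $\rho$, which depends on $s$ and on the atom of $\CC$, is the function of Lemma~\ref{lem:noise}. We will show that $\rho'(Y)\to0$ in probability.

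Fix $l\in\N$, and put $k=\lfloor s\rfloor+l$ and $\mathcal G=\sigma(s,Z,\theta,\CC,[x]_k)$. Take a conditionally independent copy of all the variables given $\mathcal G$, and mark it with a star. Both $R$ and the function $\rho$ are $\mathcal G$-measurable, so
\begin{equation}\label{eq:flat}
 \rho(Y)-\rho(Y^*)\to0\quad\text{in }L^2.
\end{equation}
As $|x-x^*|\le C2^{-k}$, we get from \eqref{eq:shift} and \eqref{eq:Dn} that
\begin{equation}\label{eq:YY}
 Y-Y^*=2^s\im\bigl(D_n'(x^*)(x-x^*)\bigr)+O(2^{-s}+2^{s-n}).
\end{equation}
The error term tends to zero in probability. In particular, $|Y-Y^*|\le C2^{-l}$ with probability tending to one.

We claim that $1/|Y-Y^*|$ is bounded in probability as $n\to\infty$. The main term of \eqref{eq:YY} has modulus $2^s|D_n'(x^*)|\dist(x,\Gamma)$, where $\Gamma$ is a line determined by $\mathcal G$ and $x^*$. The factor $|D_n'(x^*)|$ converges in law to $|D'(x)|$, which is positive by Lemma~\ref{lem:nonzero}. To bound the distance from below, fix $m$. By the chain rule and \eqref{eq:small},
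\[
 \sum_{j\le n+l}I([x]_{j+m};\theta,\CC\mid[x]_j)\le mI([x]_{n+l+m};\theta,\CC)=o(n).
\]
By Pinsker's inequality, the law of $[x]_{k+m}$ given $(\mathcal G,x^*)$ thus differs from its law given $[x]_k$ by $o(1)$ in mean total variation. The $2^{-k-m}$-neighborhood of $\Gamma$ meets at most $C2^m$ cubes of $\DD_{k+m}$ inside $[x]_k$. For $1<\gamma<\beta$ and large $m$ we conclude that
\[
 \limsup_{n\to\infty}\PP\bigl(\dist(x,\Gamma)\le2^{-k-m}\bigr)\le\Av(Q^2_{m,\gamma}).
\]
The right-hand side tends to zero as $m\to\infty$ by Lemma~\ref{lem:uniform}, and the claim follows.

By the claim and \eqref{eq:flat}, the quotient $(\rho(Y)-\rho(Y^*))/(Y-Y^*)$ tends to zero in probability. If $C2^{-l}\le1/(8\Lambda)$, then by Lemma~\ref{lem:noise}(3) it differs from $\rho'(Y)$ by at most $CC_\Lambda2^{-l}$, outside an event of probability $3/\Lambda+o(1)$. The variable $\rho'(Y)$ depends on neither $l$ nor $\Lambda$. Taking first $\Lambda$ and then $l$ large shows that $\rho'(Y)\to0$ in probability.

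Now Lemma~\ref{lem:noise}(2) gives $\limsup\EE\tilde R^2=\limsup\EE\rho'(Y)\le0$, and hence $\EE\hat R^2\to0$. By Lemma~\ref{lem:noise}(1) and \eqref{eq:capacity},
\[
 n(1-\EE\hat R^2)\le I(\theta;2^n\theta+Z\mid\CC,F)\le H([\theta]_n\mid\CC,F)+C.
\]
Removing $P'$ and $J$ from the conditioning completes the proof.
\end{proof}

\subsection{Projections in every direction}\label{sec:all}

We next count tubes through a common point, as Wu \cite{Wu} does in his proof of Furstenberg's intersection conjecture.

\begin{lemma}\label{lem:tubes}
Every direction process satisfies $\EE H_n(\Pi_{\theta_0}G_{\iii_0}\mu_0)\to1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $y=\Pi_{\theta_0}G_{\iii_0}(x)$. The law of $x$ given $(\FF_0,\theta_0)$ is $\mu_0$, so the expectation in question is $\frac1nH([y]_n\mid\FF_0,\theta_0)$. This is at most $1+C/n$.

Fix $\eps>0$, and let $\mathcal E$ consist of the cubes $E\in\DD_n$ with $\mu(E)\ge2^{-(\beta+\eps)n}$. Choose $z_E\in E\cap X$ for each of them. Put $G=G_{\iii_0|_{bn}}$ and $z=\fii_{F_{bn}}(o)$. For a dyadic interval $A$ of length $2^{-n}$ with left endpoint $\theta_A\in[0,2\pi)$, let
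\[
 \mathcal T(A)=\{E\in\mathcal E:|\Pi_{\theta_A}(G(z_E)-G(z))|\le C2^{-n}\}.
\]
These families are determined by $P_{bn}$ and $F_{bn}$. Let $\mathcal T$ consist of the cubes of $\mathcal E$ which contain a point $w\in X$ with $\Pi_{\theta_0}G_{\iii_0}(w)\in[y]_n$. If the constant above is large enough, then $\mathcal T\subseteq\mathcal T([\theta_0]_n)$.

Since $G$ is bi-Lipschitz, a cube $E$ belongs to at most $C/(|z_E-z|+2^{-n})$ of the families $\mathcal T(A)$. Therefore
\[
 \sum_A\#\mathcal T(A)\le C2^{(\beta+\eps)n}\int\frac{d\mu(w)}{|x-w|}.
\]
The integral is almost surely finite because $\beta>1$. So the sum is at most $2^{(\beta+2\eps)n}$ with probability tending to one, and then at most $2^{(1-\eps)n}$ intervals have $\#\mathcal T(A)>2^{(\beta-1+3\eps)n}$. If $[\theta_0]_n$ belongs to a list of this size with probability $\pi_n$, the list being determined by $(P_{bn},F_{bn})$, then $H([\theta_0]_n\mid P_{bn},F_{bn})\le n-\eps\pi_nn+C$. Hence $\pi_n\to0$ by Lemma~\ref{lem:full}.

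Thus, with probability tending to one, $\mathcal T$ contains $[x]_n$ and has at most $2^{(\beta-1+3\eps)n}$ members. As $\mathcal T$ is determined by $\FF_0$, $\theta_0$, and $[y]_n$, we conclude from \eqref{eq:indep} that
\[
 \beta n-o(n)\le H([x]_n\mid\FF_0,\theta_0)\le H([y]_n\mid\FF_0,\theta_0)+(\beta-1+3\eps)n+o(n).
\]
Letting $\eps\to0$ finishes the proof.
\end{proof}

It remains to pass from direction processes to arbitrary directions, which we do by the local entropy averages of Hochman and Shmerkin \cite{HS}.

\begin{proof}[Proof of Proposition~\ref{prop:proj}]
Put $\delta_{r,k}(\theta)=1-H_r(\Pi_\theta G_{\iii_k}\mu_k)$. This is at least $-C/r$, and it changes by at most $C/r$ when $\theta$ changes by at most $2^{-r}$. For each $m$, choose an $\FF_0$-measurable $\theta^m_0$ which maximizes $\delta_{m,0}$ among the multiples of $2^{-m}$ in $[0,2\pi)$. Splitting the entropy according to a set admissible in the definition of $Q^1_{m,\gamma}$ gives
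\[
 (1-\gamma)Q^1_{m,\gamma}(G_{\iii_0}\mu_0)\le\delta_{m,0}(\theta_0^m)+C/m.
\]
By Lemma~\ref{lem:transfer}, it suffices to show that $\delta=\limsup_m\EE\delta_{m,0}(\theta_0^m)\le0$.

Define $\theta_k^m$ for $k\ge0$ by \eqref{eq:rec}. Average the laws of $((a_{k+j})_{j\in\Z},\theta_k^m)$ over $0\le k\le bm$, and pass to a weak limit along a subsequence realizing $\delta$. The limit is invariant under the homeomorphism of $\II^\Z\times(\R/2\pi\Z)$ given by the shift and \eqref{eq:rec}. All these measures have the same first marginal, so the integrals of $f(a)g(\theta)$ converge whenever $f$ is bounded and measurable and $g$ is continuous. Since $\theta_k^m$ is $\FF_k$-measurable, these integrals vanish when $\EE(f\mid\FF_0)=0$. The limit therefore defines a direction process $(a_k,\theta_k)$.

Fix $r$ and let $y=\Pi_{\theta_0^m}G_{\iii_0}(x)$. By \eqref{eq:zoom} at the time $t(k)$,
\[
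 H([y]_{k+r}\mid[y]_k,\FF_0)\ge H([y]_{k+r}\mid\FF_{t(k)})-C\ge r\bigl(1-\EE\delta_{r,t(k)}(\theta^m_{t(k)})\bigr)-C.
\]
The sum of the left-hand sides over $k<m$ is at most $rH([y]_{m+r}\mid\FF_0)$. Applying \eqref{eq:time} to the nonnegative numbers $\delta_{r,j}(\theta^m_j)+C/r$, we get
\[
 \EE\delta_{m,0}(\theta_0^m)\le\frac Cm\sum_{j\le bm}\EE\delta_{r,j}(\theta_j^m)+\frac Cr+\frac rm.
\]
Linear interpolation on a grid of mesh at most $2^{-r}$ approximates $\delta_{r,0}$ to within $C/r$ by a finite sum of products $f(a)g(\theta)$. Letting $m\to\infty$ thus gives $\delta\le C\,\EE\delta_{r,0}(\theta_0)+C/r$. By Lemma~\ref{lem:tubes}, the right-hand side tends to zero as $r\to\infty$.
\end{proof}

\section{Dimension of ergodic measures}\label{sec:dim}

Throughout this section $\Phi$ satisfies one of the hypotheses of Theorem~\ref{thm:dim}, and $\beta$ is not an integer. In both cases the exponential separation condition holds, in the plane by \cite[Theorem~1.1]{K}. Section~\ref{sec:point} turns this separation of maps into a separation of their values at a typical point. Section~\ref{sec:growth} shows that most components gain entropy under convolution, and Section~\ref{sec:proof} combines the two.

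\subsection{Separation at a typical point}\label{sec:point}

The following lemma uses $\beta>0$, and it fails, for example, for a measure sitting at a common fixed point of two generators.

\begin{lemma}\label{lem:point}
There is $M\in\N$ such that, along an infinite sequence of $n$,
\[
 \PP\bigl(|\fii_\uuu(x)-\fii_\vvv(x)|>2^{-Mn}\text{ for all distinct }\uuu,\vvv\in\II^n\bigr)\to1.
\]
\end{lemma}

\begin{proof}
Let $c<1$ be a separation constant, and choose $K$ with $\lambda^{K+1}<c^3$. Let $n'$ be a large length at which the separation holds, and put $n=\lfloor n'/2\rfloor$. Take distinct $\uuu,\vvv\in\II^n$ and write $f=\fii_\uuu-\fii_\vvv$. By Lemma~\ref{lem:dist}, the derivatives of $f$ up to order $K+1$ are at most $C$.

Each $z\in X$ lies in $\fii_\iii(X)$ for some $\iii\in\II^{n'-n}$. As $\uuu\iii\ne\vvv\iii$, there is a point within $C\lambda^n$ of $z$ at which $|f|\ge c^{3n}$. For large $n$, Taylor's formula gives
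\begin{equation}\label{eq:jet}
 \max_{0\le j\le K}|f^{(j)}(z)|\ge C^{-1}c^{3n}\qquad\text{for all }z\in X.
\end{equation}

Let $M'\in\N$, choose $M$ with $2^{-M}\le c^42^{-KM'}$, and put $S=\{z\in X:|f(z)|\le2^{-Mn}\}$. Suppose that a ball of radius $c^{4n}$ contains points $z_0,\ldots,z_K\in S$ at mutual distance at least $2^{-M'n}$. For $j\le K$, the divided difference $f[z_0,\ldots,z_j]$ has modulus at most $(K+1)2^{-Mn}2^{KM'n}\le Cc^{4n}$. By the Hermite--Genocchi formula, it is an average of $f^{(j)}/j!$ over the convex hull of the points, so it equals $f^{(j)}(z_0)/j!+O(c^{4n})$. This contradicts \eqref{eq:jet} for large $n$.

Hence $S$ is covered by $Cc^{-4dn}$ balls of radius $2^{-M'n}$. The union of the sets $S$ over all pairs of words meets at most $C(N^2c^{-4d})^n$ cubes of $\DD_{M'n}$. If $M'$ is so large that $N^2c^{-4d}<2^{\beta M'/2}$, then the $\mu$-measure of this union tends to zero by exact-dimensionality.
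\end{proof}

\subsection{Growth under convolution}\label{sec:growth}

Let $V$ be a linear subspace of $\R^d$. A probability measure $\eta$ is \emph{$(V,\eps)$-concentrated} if it gives mass at least $1-\eps$ to the $\eps$-neighborhood of a translate of $V$. It is \emph{$(V,\eps,m)$-saturated} if $H_m(\eta)\ge H_m(\Pi_{V^\perp}\eta)+\dim V-\eps$, where $\Pi_{V^\perp}$ is the orthogonal projection. We use the following inverse theorem of Hochman \cite[Theorem~2.8]{HochmanRd}.

\begin{theorem}\label{thm:inverse}
Let $B,\eps>0$ and let $m$ be sufficiently large. Then there is $\delta>0$ such that the following holds for all large $r$. If $\eta$ and $\varsigma$ are probability measures on $[-B,B]^d$ with $H_r(\eta*\varsigma)<H_r(\eta)+\delta$, then there are subspaces $V_0,\ldots,V_r$ such that, with probability greater than $1-\eps$, the component $\eta^{z,j}$ is $(V_j,\eps,m)$-saturated and $\varsigma^{w,j}$ is $(V_j,\eps)$-concentrated. Here $j$ is uniform in $\{0,\ldots,r\}$, the points $z$ and $w$ have laws $\eta$ and $\varsigma$, and the three are independent.
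\end{theorem}

\begin{lemma}\label{lem:growth}
For all $B\ge1$ and $\kappa>0$ there is $\delta>0$ such that the following holds for all large $r$. Let $\mathcal R$ be the set of measures $\eta$ for which some probability measure $\varsigma$ on $[-B,B]^d$ satisfies $H_r(\varsigma)\ge\kappa$ and $H_r(\eta*\varsigma)<H_r(\eta)+\delta$. Then $\Av(\mathbf1_{\mathcal R})\le\kappa$.
\end{lemma}

\begin{proof}
Let $\eps_0=\frac13\dist(\beta,\Z)$, and let $\mathcal S_m$ be the set of measures which are $(V,\eps_0,m)$-saturated for some $V\ne\{0\}$. We first show that $\Av(\mathbf1_{\mathcal S_m})\to0$. If $\beta<1$, then every member of $\mathcal S_m$ has $H_m\ge\beta+\eps_0$, and Lemma~\ref{lem:uniform} applies. If $1<\beta<2$, then a member of $\mathcal S_m$ either has $H_m\ge2-2\eps_0\ge\beta+\eps_0$, or has a projection of rank one with $H_m<1-\eps_0$. The first alternative is handled by Lemma~\ref{lem:uniform}, and the second by \eqref{eq:QH} and Proposition~\ref{prop:proj}.

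Let $\eps\le\min\{\eps_0,\kappa/8\}$ be small and put $m'=\lfloor\log(1/\eps)\rfloor$. A $(\{0\},\eps)$-concentrated component has $H_{m'}\le C/m'$. Choose a large $m$ with $\Av(\mathbf1_{\mathcal S_m})\le\kappa^2/8$, and let $\delta$ be given by Theorem~\ref{thm:inverse}.

Let $\eta\in\mathcal R$ be a component of $\mu$, with witness $\varsigma$ and subspaces $V_j$. Up to an error which vanishes as $r\to\infty$, the entropy $H_r(\varsigma)$ is the mean of $H_{m'}(\varsigma^{w,j})$. If $\eps$ is small enough and $r$ is large, it follows that $V_j\ne\{0\}$ for a proportion at least $\kappa/4$ of the indices. Hence $\eta^{z,j}\in\mathcal S_m$ with probability at least $\kappa/8$. A random component of level $j$ of $\mu^{x,k}$ has the law of $\mu^{x,k+j}$, so $\frac\kappa8\Av(\mathbf1_{\mathcal R})\le\Av(\mathbf1_{\mathcal S_m})\le\kappa^2/8$.
\end{proof}

\subsection{The dimension dichotomy}\label{sec:proof}

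If $h>\beta\chi$, then many words share a cube. We show that they act at smaller scales as random translations, and so produce more entropy than $\mu$ has.

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
If $\beta=d$, then the first alternative holds. It therefore suffices to derive a contradiction from $\beta\notin\Z$ and $h>\beta\chi$. Let $n$ run along the sequence of Lemma~\ref{lem:point}, and put
\[
 L=(M+1)n,\qquad\kappa=\frac{h-\beta\chi}{8(M+1)},\qquad W=P_n,\qquad\Delta=\Delta(W).
\]
Write $v(E)$ for the lower corner of a dyadic cube $E$. Let $g=2^{\ell(W)}(\fii_W-v(\Delta))$ and $y=g(x)$. By Lemma~\ref{lem:dist}, the functions $g$, $g'$, $1/g'$, and $g''$ are bounded by $C$. Given $\Delta$, the cubes $[y]_L$ and $[x_{-n}]_{\ell(W)+L}$ determine each other. So \eqref{eq:cube} and stationarity give
\begin{equation}\label{eq:upper}
 H([y]_L\mid\Delta)=\beta L+o(n).
\end{equation}
On the event of Lemma~\ref{lem:point}, the triple $(x,\Delta,[y]_L)$ determines $W$. Since $H(W\mid x)\ge hn$, it follows from \eqref{eq:cube} that
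\begin{equation}\label{eq:lower}
 H([y]_L\mid\Delta,x)\ge hn-H(\Delta)-o(n)=8\kappa L-o(n).
\end{equation}

Fix a large $r$. Let $z_k\in X\cap[x]_k$ be a point which depends only on the cube $[x]_k$, and let $\zeta=v([g'(z_r)]_r)$. Then $C^{-1}\le|\zeta|\le C$, and $\zeta$ takes at most $C2^{dr}$ values. For $r\le k\le L-r$ put $w_k=v([g(z_k)]_k)$ and
\[
 U_k=2^k(x-v([x]_k)),\qquad S_k=2^k\zeta^{-1}(g(z_k)-w_k)-2^k(z_k-v([x]_k)).
\]
We have $|S_k|\le B$ for a constant $B\ge1$ which depends only on $\Phi$. Taylor's formula at $z_k$ gives
\begin{equation}\label{eq:linear}
 y=w_k+2^{-k}\zeta\bigl(S_k+U_k+O(2^{-r})\bigr).
\end{equation}
Let $\BB_k=\sigma(\Delta,\zeta,[x]_k,w_k)$, and let $\varsigma_k$ be the conditional law of $S_k$ given $\BB_k$. Note that $w_k$ and $[y]_k$ confine each other to $C$ values. Below, $\langle\cdot\rangle$ denotes the expectation averaged over $r\le k\le L-r$, and $o(1)$ refers to $n\to\infty$ with $r$ fixed.

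We first show that the translations $S_k$ carry entropy. By \eqref{eq:linear},
\[
 H([S_k]_r\mid\BB_k)\ge H([y]_{k+r}\mid\BB_k,x)-C\ge H([y]_{k+r}\mid[y]_k,\Delta,\zeta,x)-C.
\]
Summing over $k$ and using \eqref{eq:lower} gives $\langle H_r(\varsigma_k)\rangle\ge8\kappa-C/r-o(1)$. Since $H_r(\varsigma_k)\le3$ for large $r$, we obtain, for large $r$ and $n$,
\begin{equation}\label{eq:many}
 \langle\mathbf1_{\{H_r(\varsigma_k)\ge\kappa\}}\rangle\ge2\kappa.
\end{equation}

Next we show that adding them produces no entropy. By \eqref{eq:linear} again,
\[
 H([S_k+U_k]_r\mid\BB_k)\le H([y]_{k+r}\mid[y]_k,\Delta)+C,
\]
and by \eqref{eq:upper} the average of the right-hand side over $k$ is at most $\beta r+C+o(1)$. Moreover, by \eqref{eq:indep},
\[
 \sum_kI([x]_{k+r};W\mid[x]_k)\le rI(x;W)=o(n).
\]
Both $S_k$ and $\BB_k$ are determined by $W$ and $[x]_k$. By Pinsker's inequality, the conditional law of $([S_k]_r,[U_k]_r)$ given $\BB_k$ is therefore within $o(1)$, in averaged total variation, of its law under $\varsigma_k\times\mu^{x,k}$. This pair ranges over a finite set which does not depend on $n$, and entropy is uniformly continuous on the laws on a finite set. Hence
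\begin{equation}\label{eq:nogain}
 \langle H_r(\varsigma_k*\mu^{x,k})\rangle\le\beta+C/r+o(1).
\end{equation}

On the other hand, concavity of entropy gives $H_r(\varsigma_k*\mu^{x,k})\ge H_r(\mu^{x,k})-C/r$ in all cases. By \eqref{eq:many} and Lemma~\ref{lem:growth}, there is a gain of $\delta$ with averaged probability at least $\kappa-o(1)$. With \eqref{eq:mean} this gives
\[
 \langle H_r(\varsigma_k*\mu^{x,k})\rangle\ge\beta+\kappa\delta-C/r-o(1).
\]
As $\delta$ does not depend on $r$, this contradicts \eqref{eq:nogain} for large $r$.
\end{proof}

\section{The $L^q$-spectrum}\label{sec:Lq}

In Section~\ref{sec:var} we express the spectrum through the dimensions of projected ergodic measures and deduce Theorem~\ref{thm:Lq}. Section~\ref{sec:examples} shows that the exceptional terms and the planar hypothesis are needed.

\subsection{A variational formula}\label{sec:var}

The following formula requires no separation. Its proof adapts Misiurewicz's proof of the variational principle for pressure; see \cite[Chapter~9]{Walters}. Measures adapted to the moment sums were constructed earlier by Feng \cite{Feng}.

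\begin{proposition}\label{prop:var}
For every conformal iterated function system and every $q>1$,
\[
 \tau(q)=\inf\Bigl\{q\,\frac{e(\nu)-h(\nu)}{\chi(\nu)}+(q-1)\dim(\pi\nu):\nu\text{ is ergodic}\Bigr\}.
\]
\end{proposition}

\begin{proof}
Let $\nu$ be ergodic, and use the notation of Section~\ref{sec:process}. Fix a small $\eps>0$, let $k$ be large, and put $n=\lceil k/(\chi-\eps)\rceil$. There is a family of at most $2^{(\beta+\eps)k}$ cubes of $\DD_k$ such that, with probability at least $\frac12$, the point $x$ lies in one of them, $\|\fii_{F_n}'\|\le2^{-k}$, and $p_{F_n}\ge2^{-n(e(\nu)-h+\eps)}\nu([F_n])$. This follows from exact-dimensionality, the ergodic theorem, and the Shannon--McMillan--Breiman theorem. Summing over the corresponding words, we find $C2^{(\beta+\eps)k}$ cubes of total $\mu_{\mathbf p}$-measure at least $\frac122^{-n(e(\nu)-h+\eps)}$. H\"older's inequality gives
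\[
 \tau(q)\le q\,\frac{e(\nu)-h+\eps}{\chi-\eps}+(q-1)(\beta+\eps),
\]
so $\tau(q)$ is at most the infimum.

For the converse, let $M_n(E)$ be the sum of $p_\uuu$ over the words $\uuu\in\II^n$ with $\Delta(\uuu)=E$, and let $Z_{n,k}=\sum_{E\in\DD_k}M_n(E)^q$. Decompose $\mu_{\mathbf p}$ over the words at which $\|\fii_\uuu'\|$ first falls to $2^{-k}$ or below. They have length at most $bk$ and level between $k$ and $k+C$. By Minkowski's inequality, the $q$-th moment sum at level $k$ is at most a constant times $k^q$ times the largest of the corresponding $Z_{n,k'}$. So there is a sequence of pairs $(n,k)$, both tending to infinity, with $\log Z_{n,k}\ge-\tau(q)k-o(k)$.

For such a pair, let $W\in\II^n$ be a random word with
\[
 \PP(W=\uuu)=p_\uuu M_n(\Delta(\uuu))^{q-1}/Z_{n,k}\qquad\text{whenever }\ell(\uuu)=k.
\]
Then $\PP(\Delta(W)=E)=M_n(E)^q/Z_{n,k}$, and a direct computation gives
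\begin{equation}\label{eq:Z}
 \log Z_{n,k}=q\,\EE\log p_W+H(W)+(q-1)H(W\mid\Delta(W)).
\end{equation}
Extend $W$ by a fixed infinite tail, average the laws of its first $n$ shifts, and pass to a weak limit $\nu$. This measure is invariant, $k/n\to\chi(\nu)$ by bounded distortion, and $\frac1n\EE\log p_W\to-e(\nu)$.

Fix $r$ and consider a splitting $W=\uuu\vvv\iii$ with $|\vvv|=r$. The point $\fii_{\vvv\iii}(o)$ lies in $\fii_\uuu^{-1}(\Delta(W))$, a set of diameter at most $C\|\fii_\vvv'\|$ by Lemma~\ref{lem:dist}, and it is within $C\|\fii_\vvv'\|$ of $\fii_\vvv(o)$. Hence $\Delta(W)$ and $\uuu$ confine $\Delta(\vvv)$ to $C$ values at each of at most $Cr$ levels, and
\[
 H(\vvv\mid\Delta(W),\uuu)\le H(\vvv\mid\Delta(\vvv))+\log(Cr).
\]
Cut $W$ into consecutive blocks of length $r$, apply the chain rule, and average over the $r$ positions of the first cut. Conditional entropy is a concave and continuous function of the law of a block. Writing $H_\nu$ for entropy computed under $\nu$, we get
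\[
 \limsup\tfrac1nH(W\mid\Delta(W))\le\tfrac1r\bigl(H_\nu(F_r)-H_\nu(\Delta(F_r))+\log(Cr)\bigr).
\]
In the same way, $\limsup\frac1nH(W)\le\frac1rH_\nu(F_r)$. Inserting these bounds in \eqref{eq:Z} and letting $r\to\infty$ gives
\[
 \tau(q)\chi(\nu)\ge q(e(\nu)-h(\nu))+(q-1)\liminf_{r\to\infty}\tfrac1rH_\nu(\Delta(F_r)).
\]
The quantities $\chi$, $e$, and $h$ are the integrals of their values over the ergodic components of $\nu$. By concavity and Fatou's lemma, the last term is at least the corresponding integral. So the inequality holds for some ergodic component $\nu'$. For this measure the lower limit equals $\chi(\nu')\dim(\pi\nu')$ by \eqref{eq:cube}, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lq}]
Write $\Lambda_q(\nu)$ for the quantity minimized in Proposition~\ref{prop:var}. By the variational principle for pressure \cite[Chapter~9]{Walters}, $\tilde\tau(q)$ is the infimum of $(qe(\nu)-h(\nu))/\chi(\nu)$ over the ergodic measures. This quotient is at least $\Lambda_q(\nu)$, with equality when $\dim(\pi\nu)=h(\nu)/\chi(\nu)$. Hence $\tau(q)\le\tilde\tau(q)$. By \eqref{eq:alpha}, we also have $\tau(q)\le\alpha_kq-k$ for $0\le k\le d$.

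Conversely, let $\nu$ be ergodic. By Theorem~\ref{thm:dim}, its projection has dimension $h(\nu)/\chi(\nu)$ or an integer dimension $k\in\{0,\ldots,d\}$. In the first case $\Lambda_q(\nu)\ge\tilde\tau(q)$, and in the second $\Lambda_q(\nu)\ge\alpha_kq-k$. Taking $\nu=\mathbf p^\N$ shows that $\alpha_d=d$, and both formulas follow.

Finally, $\tau(q)/q$ is nondecreasing, by the monotonicity of $\ell^q$-norms. Its limit $\alpha$ thus satisfies $\tau(q)\le\alpha q\le\alpha_0q$, so $\alpha$ may replace $\alpha_0$.
\end{proof}

\subsection{Examples}\label{sec:examples}

The first two examples show that neither $\alpha_0q$ nor $\alpha_1q-1$ can be left out of the planar formula. The mechanism of the first, a common fixed point, is the one found in \cite{Usuki}. In all three examples the weights are equal.

\begin{example}
On the unit disc let
\[
 \fii_1(z)=\frac z{10},\qquad\fii_2(z)=\frac z{10}+\frac{z^2}{100},\qquad\fii_3(z)=\frac z{10}+\frac{iz^2}{100}+\frac45.
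\]
This system is taken from \cite[Section~5.4]{K}, where it is shown to satisfy \eqref{eq:sep}. The uniform Bernoulli measure on $\{1,2\}^\N$ has positive entropy and projects to the point $0$, so $\alpha_0\le\log(3/2)/\log10<\frac15$. As $|\fii_j'|\ge\frac2{25}$, we have $\tilde\tau(q)>\frac25(q-1)$. Since $\alpha_1\ge1$, Theorem~\ref{thm:Lq} gives $\tau(q)=\alpha_0q$ for all $q\ge2$, and the other three terms are strictly larger.
\end{example}

\begin{example}
On the unit disc, for a small $\eps>0$, let
\[
 \fii_j(z)=\frac z4+\frac{\eps z^{j+1}}{j(j+1)}+\frac j{10},\qquad j\in\{1,\ldots,5\}.
\]
Then $T_j(z)=4\eps z^{j-1}+O(\eps^2)$. The two sides of \eqref{eq:gap} are $8\eps+O(\eps^2)$ and $\frac83\eps+O(\eps^2)$, so \eqref{eq:sep} holds. The attractor is real, whence $\alpha_1=1$. There are five maps of ratio close to $\frac14$, so $h/\chi>1$ for $\mathbf p^\N$ and $\tilde\tau(q)>q-1$. A short interval meets at most two of the sets $\fii_j(X)$, so the Frostman exponent is positive. Thus $\dim\mu_{\mathbf p}=1$, and for $q$ close to $1$ the minimum in Theorem~\ref{thm:Lq} is attained only by $\alpha_1q-1$.
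\end{example}

\begin{example}
Let $t_1,\ldots,t_5$ be real algebraic numbers which are linearly independent over the rationals. On a large disc consider the ten maps $z\mapsto z/4+t_j+ik$, where $1\le j\le5$ and $k\in\{0,1\}$. The two coordinate systems have algebraic parameters and no exact overlaps, so they, and the planar system, are exponentially separated at every level; see \cite{Hochman}. The self-similar measure is the product of a measure of dimension $1$, by \cite{Hochman}, and a measure of dimension $\frac12$. Its dimension $\frac32$ is neither an integer nor equal to $h/\chi=\log10/\log4$. Hence \eqref{eq:sep} cannot be weakened to exponential separation in Theorem~\ref{thm:dim}(2).
\end{example}

Theorem~\ref{thm:Lq} determines the shape of the spectrum, but it does not decide for which systems the exceptional terms are active.

\begin{question}
Let $\Phi$ be an analytic system with separated pre-Schwarzians, and suppose that an ergodic measure of positive entropy projects to dimension zero. Must two distinct compositions of the same length have a common fixed point?
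\end{question}

\end{document}
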